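\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,epigraph}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\phys}{\mathsf{phys}}
\newcommand{\ini}{\mathsf{in}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Statistical determinism in the inviscid limit]{Statistical determinism in the inviscid limit of the planar Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the inviscid limit of the unforced two-dimensional Navier--Stokes equations can be a \emph{unique, universal and random} solution of the Euler equations. The initial vorticity is a fixed compactly supported finite measure, made of countably many point vortices. It is displaced by a random error of size $\eps$, and the viscosity satisfies $\nu\le\eps^N$ for a fixed $N$. We show that the solutions converge in law as $\eps\to0$, without passing to a subsequence. The limit has no atoms at any positive time. It does not depend on the distribution of the error, and it is unchanged if viscosity is replaced by smoothing of the data or of the Biot--Savart kernel. The limit is obtained from the physical measure of an explicit chaotic map of the circle.
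\end{abstract}

\maketitle

\setlength{\epigraphwidth}{0.8\textwidth}
\setlength{\epigraphrule}{0pt}
\epigraph{\it ``Does the flap of a butterfly's wings in Brazil set off a tornado in Texas?''}{--- Edward N. Lorenz (1972)}

\section{Introduction}

Consider the unforced vorticity equation in the plane $\mathbb R^2=\C$,
\begin{equation}\label{NS}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad K(z)=i/\bar z,
\end{equation}
where the usual factor $2\pi$ is absorbed into $\omega$. For $\nu>0$, it has a unique global solution whenever the initial vorticity is a finite measure \cite{GMO,GG}. For $\nu=0$, singular data may have many solutions.

The hypothesis of \emph{spontaneous stochasticity}, which goes back to Lorenz \cite{Lor}, says what should replace uniqueness. Add a small random error, and let it vanish together with the viscosity. Then the law of the solution should converge, the limit should not be a Dirac mass, and it should not depend on the details of the error or of the regularization. Drivas, Mailybaev and Raibekas \cite{DMR} proved these three properties for ordinary differential equations with a chaotic point singularity, which they proposed as a toy model of a fluid. Here we prove all three for equation \eqref{NS} itself, with a specially constructed initial vorticity.

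\subsection{Model}

Let $\mathcal M$ be the space of finite signed measures on $\C$ with the norm
\[
\|\omega\|_*=\sup\Big\{\int\varphi\,d\omega:\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1\Big\},
\]
and let $\mathcal X=C([0,1];\mathcal M)$. Following \cite{Sch}, a path $\omega\in\mathcal X$ is a weak solution of the Euler equations if, for all test functions $\varphi$,
\begin{equation}\label{weak}
\frac{d}{dt}\int\varphi\,d\omega_t=\iint H_\varphi\,d\omega_t\,d\omega_t,\qquad
H_\varphi(x,y)=\tfrac12K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big),
\end{equation}
with $H_\varphi(x,x)=0$. For $\omega_t=\sum_ng_n\delta_{z_n(t)}$, this corresponds to the Helmholtz--Kirchhoff system
\begin{equation}\label{PV}
\dot z_n=\sum_{l\ne n}g_lK(z_n-z_l).
\end{equation}

Our initial vorticity $\omega^\ini$ consists of triples of vortices, which we call \emph{levels}. Level $j=1,2,\dots$ has circulations $(2\gamma_j,2\gamma_j,-\gamma_j)$ and lies near the point $2^{-j}$. It almost collapses at a time $t_j$, and then expands again. Both $\gamma_j$ and $t_j$ decrease rapidly to zero. The orientation of the expanding triple depends on how narrowly the collapse was missed, and this is decided by the orientation of level $j+1$. We will arrange that the two orientations are related, up to a small error, by the map
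\begin{equation}\label{T}
T(x)=-4k\log|\sin x|,\qquad x\in\T=\mathbb R/\pi\mathbb Z,
\end{equation}
where $k$ is a constant. Infinitely many iterations of $T$ thus take place before any positive time.

\begin{proposition}[Convergence to equilibrium]\label{p:T}
For $k\ge50$, the map $T$ has an invariant probability measure $\mu_\phys$ with a density $f_*$ satisfying $\frac2{5\pi}\le f_*(x)\le\frac1\pi(\pi/x)^{3/5}$ on $(0,\pi)$. The transfer operator $P$ of $T$ satisfies $P^nf\to f_*$ in $L^1$ for every probability density $f$, uniformly on compact subsets of $L^1$. In particular, $T$ is mixing.
\end{proposition}

We denote by $\hat\mu_\phys$ the law of the sequence $(x_j)_{j\ge1}\in\T^{\mathbb N}$ in which $x_j=T(x_{j+1})$ and every $x_j$ has law $\mu_\phys$.

\subsection{Assumptions}

\subsubsection{(i) On the regularization}

\begin{definition}\label{d:reg}
Let $\nu\ge0$. A path $\omega\in\mathcal X$ is a \emph{$\nu$-regularized solution} with datum $\omega^0\in\mathcal M$ if the following hold.
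\begin{enumerate}
\item[(a)] $\|\omega_0-\omega^0\|_*\le\nu$, and $|\omega_t|(\C)\le|\omega^0|(\C)+\nu$ for all $t$.
\item[(b)] There is a kernel $K_\nu(z)=\mathsf k(|z|)K(z)$, with $\mathsf k$ continuous and $0\le1-\mathsf k(s)\le\min(1,\nu/s^2)$, such that for all $t$ and all compactly supported $\varphi\in C^1([0,1];C^2)$,
\[
\bigg|\Big[\int\varphi_s\,d\omega_s\Big]_0^t-\int_0^t\Big(\int\partial_s\varphi_s\,d\omega_s+\iint H^\nu_{\varphi_s}\,d\omega_s\,d\omega_s\Big)ds\bigg|\le\nu\sup_s\|\varphi_s\|_{C^2}.
\]
Here $H^\nu_\varphi$ is defined as in \eqref{weak}, with $K_\nu$ in place of $K$.
\end{enumerate}
\end{definition}

Our data have total variation less than $1/2$. For such data, the definition covers the Navier--Stokes solution with any viscosity in $(0,\nu]$. It also covers smooth Euler solutions with the datum mollified at scale $\nu$, the vortex-blob method $\mathsf k=s^2/(s^2+\nu)$, the Euler-$\alpha$ equations with $\alpha^2\le c\nu$, and combinations of these.

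\subsubsection{(ii) On the random error}
The error displaces each point $z$ of the unit disc to $z+\eps\xi(z)$, where $\xi$ is a $C^2$ vector field on the closed disc. The complex derivative $\bar\partial\xi$ is the strain of this field.

\begin{definition}\label{d:err}
A random field $\xi$ is an \emph{admissible error} if $\xi=\xi_0+a_1\xi_1+a_2\xi_2$, where $\xi_1,\xi_2$ are deterministic, $\bar\partial\xi_1(0)$ and $\bar\partial\xi_2(0)$ are linearly independent over $\mathbb R$, and $a=(a_1,a_2)$ has a density conditionally on the random field $\xi_0$.
\end{definition}

Every Gaussian $C^2$ field with nondegenerate strain at the origin is admissible: take $a=\bar\partial\xi(0)$ and use linear regression. So is $\xi(z)=a\bar z$ for any random $a\in\C$ with a density.

\subsection{Formulation of the main result}

\begin{theorem}[Statistical determinism]\label{main}
There exist constants $k\ge50$ and $N$, a finite measure $\omega^\ini=\sum_ng_n\delta_{z_n^\ini}$ supported in the unit disc, and a probability measure $\bP$ on $\mathcal X$ with the following properties.
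\begin{itemize}
\item[(i)] Let $\xi$ be any admissible error. For each $\eps>0$, let $\omega^\eps$ be any random $\nu$-regularized solution with $\nu\le\eps^N$ and datum $(\mathrm{id}+\eps\xi)_*\omega^\ini$. Then
\[
\operatorname{Law}(\omega^\eps)\to\bP\quad\text{weakly on $\mathcal X$ as }\eps\searrow0.
\]
\item[(ii)] $\bP$-almost every path is a weak solution of the Euler equations with initial value $\omega^\ini$. It has the form $\sum_ng_n\delta_{z_n(t)}$, where the $z_n$ are $C^1$ solutions of \eqref{PV} that never meet.
\item[(iii)] For every $t\in(0,1]$, the law of $\omega_t$ under $\bP$ has no atoms.
\end{itemize}
Moreover, there is a measurable map $\mathcal R$ from backward orbits of $T$ to Euler solutions such that
\begin{equation}\label{formula}
\bP=\mathcal R_*\hat\mu_\phys.
\end{equation}
\end{theorem}

The measure $\bP$ is chosen before the error and the regularization, so part (i) asserts both existence and universality of the limit. The randomness reaches the largest scale of the flow: with probability close to one, $x_1$ gives the orientation of the first triple up to a small error, and this triple carries almost all of the circulation. The theorem also has a consequence for predictability.

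\begin{corollary}\label{cor}
In the setting of Theorem~\ref{main}(i), the pair $(\xi,\omega^\eps)$ converges in law to $\operatorname{Law}(\xi)\otimes\bP$. Two independent experiments converge in law to $\bP\otimes\bP$, and their limits differ almost surely at each given $t>0$. Every path in the support of $\bP$ is a limit of smooth Navier--Stokes solutions with vanishing viscosity.
\end{corollary}

The scope of the result should be stated clearly. The datum is designed for the purpose and, like any configuration of point vortices, has infinite local kinetic energy. The randomness enters through the initial state. It must dominate the regularization, in the sense that $\nu\le\eps^N$ with $N$ large; this includes letting $\nu\to0$ first and $\eps\to0$ afterwards. We do not treat finite-energy data, or thermal noise that is weaker than the viscosity.

\subsection{Spontaneous stochasticity in the equations of fluid motion}

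The Lagrangian form of the phenomenon is well understood in the Kraichnan model \cite{BGK,LR}. For the velocity field itself, there is numerical evidence from vortex layers \cite{TBM} and shell models \cite{BMEG}; see the review \cite{MM}. Rigorous results cover the model of \cite{DMR}, discrete multi-scale systems \cite{MR} and a linear passive scalar \cite{RSV}.

For the Euler equations, earlier theorems concern non-uniqueness. Vishik \cite{Vis} proved it with a force, and Albritton, Colombo and Mescolini \cite{ACM} obtained non-unique solutions of that forced problem as inviscid limits along subsequences. Unforced examples with vorticity in $L^p$ have appeared recently; see \cite{HQSZ} and the references there. These solutions are much more regular than ours, but no probability law is selected on them.

For finitely many point vortices, the inviscid limit is deterministic before the first collision \cite{Gal}; see \cite{Ngu,DT} for results near collapses and bursts. Grotto and Pappalettera \cite{GP} used bursts to construct non-unique weak solutions. Grotto, Romito and Viviani \cite{GRV} studied random continuations after a three-vortex collapse numerically. To our knowledge, convergence to a unique non-Dirac law has not been proved before for the inviscid limit of the Navier--Stokes equations.

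Several ideas below come from this literature. Identifying the limit through a physical measure is the idea of \cite{DMR}, and a chaotic map acting on phases from scale to scale appears in \cite{MR}. A cascade in which the quadrupole of one cluster triggers the next is used in \cite{HQSZ}. The near-collapse motion of three vortices is known \cite{Are,KS,GS}, and we rederive what we need. Proposition~\ref{p:ref} is a variant of the construction in \cite{GP}. Proposition~\ref{p:ws} adapts the moment method of \cite{MP,CS}, with truncated quadratic test functions as in \cite{CJ}.

\subsection{Structure of the paper}
Section~\ref{s:datum} defines the initial vorticity. Section~\ref{s:trans} describes how the orientation passes between levels, and Section~\ref{s:robust} compares regularized solutions with finite vortex systems. The proofs are given in Section~\ref{s:proofs}.

\section{Definition of the initial vorticity}\label{s:datum}

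\subsection{One triple}
We write the positions of three vortices with circulations $(2\gamma,2\gamma,-\gamma)$ as
\[
X+\sqrt\gamma\,(q/3+p),\qquad X+\sqrt\gamma\,(q/3-p),\qquad X+\sqrt\gamma\,(4q/3).
\]
Here $X$ is the center of vorticity, and $Y=(p,q)\in\C^2$. For an isolated triple, \eqref{PV} gives $\dot X=0$ and
\begin{equation}\label{free}
\dot Y=F(Y):=\Big(\frac{i\bar w}{\bar p},\frac{3i\bar w}{\bar q}\Big),\qquad w=\frac{q^2}{q^2-p^2}.
\end{equation}
The change $p\mapsto-p$ exchanges the two equal vortices, and $\simeq$ denotes equality up to this exchange. We use the variables
\[
p=\sqrt r\,e^{i\vartheta},\qquad w=1+he^{i\chi},\qquad \Lambda=|q|^2-3|p|^2,\qquad M=q^2-3p^2.
\]
For $1/10\le h\le9/10$, the quantities $|Y|$, $|q|$ and $|p\pm q|$ are comparable to $\sqrt r$. In this range a singularity can occur only at $r=0$.

For $h_*\in(1/4,1/2)$, define $\chi_*\in(0,\pi)$, $b$ and $k$ by
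\[
\cos\chi_*=\frac{8h_*^2-1}{2h_*},\qquad b=2h_*\sin\chi_*,\qquad k=\frac{1+h_*\cos\chi_*}{b}.
\]
We fix $h_*$ so close to $1/2$ that $k\ge50$. Let $Y_+$ be a point with $p=\sqrt b$ and $w=1+h_*e^{i\chi_*}$. Since $M=p^2(3-2w)/(w-1)$, the number $M_+=M(Y_+)$ is nonzero.

\begin{proposition}[Near collapse]\label{p:free}
The quantities $h$ and $\Lambda$ are first integrals of \eqref{free}. The expansion $t^{1/2+ik}Y_+$ and the collapse $(-t)^{1/2-ik}\overline{Y_+}$ are solutions with $\Lambda=0$. There are solutions $Y^\pm$ with $h=h_*$ and $\Lambda=\pm1$, and constants $c_\pm\in\mathbb R$, such that $r$ is comparable to $1+|t|$ and
\begin{equation}\label{scat}
\begin{aligned}
Y^\pm(t)&=(-t)^{1/2-ik}\big(\overline{Y_+}+O(|t|^{-1/2})\big),&&t\to-\infty,\\
Y^\pm(t)&\simeq t^{1/2+ik}\big(e^{ic_\pm}Y_++O(t^{-1/2})\big),&&t\to+\infty.
\end{aligned}
\end{equation}
Every solution with $h=h_*$ and $\Lambda\ne0$ satisfies $Y(t)\simeq e^{i\alpha'}|\Lambda|^{1/2}Y^{\sgn\Lambda}((t-t')/|\Lambda|)$ for some real $\alpha'$ and $t'$.
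\end{proposition}

A near collapse therefore turns the triple by the angle $c_\pm-2k\log|\Lambda|$. This is the origin of the logarithm in \eqref{T}.

\subsection{Interacting triples}
We set
\begin{equation}\label{scales}
t_0=1,\qquad t_j=\gamma_j^B,\qquad\gamma_{j+1}=t_j^{B^2},\qquad\delta=\gamma_1^{1/2},\qquad N=B^3.
\end{equation}
The parameters are chosen in the following order. First come a small $\sigma>0$ and then a large $B$, both depending only on $h_*$. Next we put $\eta=\sigma/(10B^2)$. Finally, $\gamma_1$ is taken sufficiently small. Constants $C_0$ depend only on $h_*$. Constants $c$, $C$ and those in $O(\cdot)$ may also depend on $\sigma$ and $B$, but never on $\gamma_1$, $j$, $\eps$ or $\xi$. In particular, any factor $C2^{Cj}$ is absorbed by a small power of $\gamma_j$.

For finitely many levels, system \eqref{PV} reads
\begin{equation}\label{sys}
\dot X_j=\sum_{l\ne j}U_{jl},\qquad\dot Y_j=F(Y_j)+\sum_{l\ne j}E_{jl}.
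\end{equation}
Here $U_{jl}$ and $E_{jl}$ are smooth functions of $(X_j-X_l,Y_j,Y_l)$, and $E_{jl}$ vanishes at $Y_j=0$. We allow the last level to be \emph{merged}, that is, replaced by a single vortex with $Y\equiv0$. A superscript $0$ on $U_{jl}$ or $E_{jl}$ means evaluation at $Y_l=0$.

\begin{lemma}\label{l:apriori}
Suppose that initially $|X_j-X_{j+1}-2^{-j-1}|\le2^{-j}/20$, $|h_j-h_*|\le1/20$ and $r_j\le1$. Then the following hold on $[0,1]$, as long as no triple collapses.
\begin{enumerate}
\item[(a)] $|X_j-X_{j+1}-2^{-j-1}|\le2^{-j}/10$, $|\dot h_j|\le C\delta$ and $|\dot r_j|\le C_0$.
\item[(b)] $U_{jl}$, $E_{jl}$ and their derivatives up to order two are bounded by $C2^{4l}\gamma_l\le\gamma_l^{1/2}$. Setting $Y_j=0$ changes $U_{jl}$ by at most $\gamma_l^{1/2}\gamma_j|Y_j|^2$.
\item[(c)] For $j<l$, both $|U_{jl}-U^0_{jl}|$ and $|E_{jl}-E_{jl}^0|/|Y_j|$ are at most $C2^{4l}\gamma_l^2|Y_l|^2$. For $l=j+1$,
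\begin{equation}\label{quad}
\overline{E_{jl}-E^0_{jl}}=-\frac{4i\gamma_l^2M(Y_l)}{(X_j-X_l)^4}\,Y_j+O\big(2^{5l}\gamma_l^2|Y_l|^2|Y_j|(|Y_j|+|Y_l|)\big).
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{Choice of the initial positions}
The Beta integral
\[
I_*=\int_0^1u^{1+2ik}(1-u)^{1-2ik}\,du=\tfrac16|\Gamma(2+2ik)|^2
\]
is positive. Put $\alpha_0=0$ and, for $j\ge1$,
\begin{equation}\label{Aalpha}
A_j=16I_*|M_+|^2\,2^{4(j+1)}\gamma_{j+1}^2t_j^3,\qquad
\alpha_j=2k\log A_j-\alpha_{j-1}-\tfrac\pi4-c_+.
\end{equation}
We construct the initial values $Y_j^\ini$ one after another, so that
\begin{equation}\label{Yin}
Y_j^\ini=t_j^{1/2-ik}e^{i\alpha_j}\big(\overline{Y_+}+O(t_j)\big).
\end{equation}

\begin{proposition}[Reference collapse]\label{p:ref}
Let $Y_l^\ini$ satisfy \eqref{Yin} for $l<j$. The system consisting of levels $1,\dots,j$ and the merged level $j+1$ has a solution on $[0,t_j)$ with $\tilde X_l(0)=2^{-l}$ for $l\le j+1$, $\tilde Y_l(0)=Y_l^\ini$ for $l<j$, and
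\[
\tilde Y_j(t_j-s)=s^{1/2-ik}e^{i\alpha_j}\big(\overline{Y_+}+\tilde v(s)\big),\qquad|\tilde v(s)|\le s.
\]
\end{proposition}

\begin{definition}\label{d:datum}
We obtain $Y_j^\ini$ from $\tilde Y_j(0)$ by multiplying $q$ by the positive number that increases $\Lambda$ by $A_j(\frac12+t_j^{1/4})$. The measure $\omega^\ini$ is the sum of all the triples with $X_j=2^{-j}$ and $Y_j=Y_j^\ini$.
\end{definition}

Since $A_j\le t_j^2$, this value satisfies \eqref{Yin}. The added term will keep $\Lambda$ positive at the moment of near collapse, whatever the orientation of level $j+1$.

\section{Transmission of the orientation between levels}\label{s:trans}

In this section $\xi$ is deterministic, with $\|\xi\|_{C^2}\le1$. Define $m=m(\eps)$ by
\[
\gamma_{m+1}\le\eps^B<\gamma_m,
\]
and take $\eps$ so small that $m\ge3$. The \emph{truncated solution} is the solution of \eqref{sys} for levels $1,\dots,m$, with the initial positions displaced by $\eps\xi$. It satisfies the hypotheses of Lemma~\ref{l:apriori}.

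We measure the relative perturbation of level $j$ by $\beta_j$, and the accuracy of our formulas by $\kappa_j$:
\[
\beta_j=\eps+A_j/t_j,\quad\kappa_j=t_j\quad(j<m),\qquad\beta_m=\eps,\quad\kappa_m=t_{m-1}.
\]
The definitions give
\begin{equation}\label{ineq}
\eps<t_{m-1}^B,\qquad\beta_j\le2\kappa_j^B,\qquad\beta_j^{B^2}\le t_j\le\kappa_j\le t_{j-1},\qquad\gamma_{j+1}^3\le A_j\le\gamma_{j+1}^2t_j.
\end{equation}
The error acts on level $j$ through the bounded linear functional
\[
Z_j=2\Re\big(t_j^{2ik}e^{-2i\alpha_j}M_+\,\bar\partial\xi(2^{-j})\big).
\]
Going down from $j=m$, we put
\begin{equation}\label{lambda}
\lambda_m=\eps t_mZ_m,\qquad\lambda_j=\eps t_jZ_j+A_j\big(\sin^2\phi_{j+1}+t_j^{1/4}\big)\quad(j<m),
\end{equation}
where $\phi_{j+1}$ is provided by the next proposition. We call level $j$ \emph{regular} if all levels $j+1,\dots,m$ are regular and $|\lambda_j|\ge\frac13\kappa_j^{1/4}\beta_jt_j$.

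\begin{proposition}[One step]\label{p:step}
Suppose that level $j$ is regular. Then the truncated solution exists beyond the time $2t_j$. On its interval of existence in $[0,1]$,
\begin{equation}\label{rbound}
r_j\ge\beta_j^2t_j,\qquad\int\frac{dt}{r_j}\le C_0\log\frac1{\beta_jt_j}.
\end{equation}
There is an angle
\begin{equation}\label{theta}
\theta_j=\alpha_j+c_{\sgn\lambda_j}-2k\log|\lambda_j|+O(\kappa_j^{1/12})
\end{equation}
such that, for $t=t_j+s\ge2t_j$,
\begin{equation}\label{burst}
Y_j(t)\simeq s^{1/2+ik}\big(e^{i\theta_j}Y_++v(s)\big),\qquad|v(s)|\le\kappa_j+C\delta s.
\end{equation}
We define the \emph{phase} of level $j$ as $\phi_j=\theta_j+\alpha_{j-1}+\pi/4$.
\end{proposition}

For $j\le m-2$, inequalities \eqref{ineq} show that $\eps\max(1,|Z_j|)\le A_j$. Hence $\beta_jt_j\le2A_j$ and $\lambda_j\ge A_j(t_j^{1/4}-t_j)$, so these levels are automatically regular once level $m-1$ is. With \eqref{Aalpha} and \eqref{theta}, this gives the following statement.

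\begin{corollary}\label{c:map}
If level $m-1$ is regular, then all levels are regular, and the truncated solution exists on $[0,1]$. We then call it a \emph{regular solution}. For $j\le m-2$, it satisfies $\lambda_j>0$, $r_j\ge A_j^2$ and
\begin{equation}\label{map}
\phi_j=-2k\log\big(\sin^2\phi_{j+1}+t_j^{1/4}\big)+O(t_j^{1/12})\pmod{2\pi}.
\end{equation}
\end{corollary}

Since $\beta_lt_l\ge\gamma_{l+1}^3$ for $l<m$, summing \eqref{rbound} also gives
\begin{equation}\label{sum}
\sum_{l<J}\int_0^1\frac{dt}{r_l}\le C_0\log\frac1{\gamma_J}\qquad(J\le m).
\end{equation}
The phase of a single deep level determines the motion of all the larger ones.

\begin{proposition}[Dependence on one phase]\label{p:cont}
Consider two regular solutions, possibly with different $\eps$ and $\xi$, both with $m\ge J+2$. If their phases $\phi_{J+1}$ are at distance at most $t_J$ in $\T$, then corresponding vortices of the levels $l<J$ are at distance at most $\gamma_J$ on the whole of $[0,1]$.
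\end{proposition}

\section{Robustness with respect to the regularization}\label{s:robust}

The regularization may destroy the levels beyond $m$, and we will know nothing about them except their total variation. The next estimate is designed for this situation. It makes no assumption on the sign, location or energy of the uncontrolled vorticity.

\begin{proposition}\label{p:ws}
There is an absolute constant $C_1$ with the following property. Let $0<\rho\le1/C_1$. Let finitely many $z_n$ solve \eqref{PV} on $[0,1]$, with
\[
\sum_n|g_n|\le1,\qquad|g_n|\ge\rho,\qquad|z_n-z_l|\ge4\rho\quad(n\ne l).
\]
Put $S(t)=\max_n\sum_{l\ne n}|g_l||z_n-z_l|^{-2}$, and suppose that
\begin{equation}\label{small}
\nu\exp\Big(C_1\int_0^1(1+S)\,dt\Big)\le\rho^{23}.
\end{equation}
Then every $\nu$-regularized solution with datum $\sum_ng_n\delta_{z_n(0)}$ satisfies
\[
\sup_t\Big\|\omega_t-\sum_ng_n\delta_{z_n(t)}\Big\|_*\le\rho.
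\]
\end{proposition}

\section{Proofs}\label{s:proofs}

The error gives the phase of level $m-1$ a density, which stays in a compact subset of $L^1$. The number of iterations of $T$ between that level and any fixed level tends to infinity as $\eps\searrow0$, so this density is forgotten. Propositions~\ref{p:cont} and~\ref{p:ws} then turn convergence of the phases into convergence of the fluid solutions.

\subsection{Proof of Proposition~\ref{p:T}}
We use an invariant cone. Put $\mathsf a=4k\ge200$. For $y\in(0,\pi)$ and $n\ge0$, let $x_n=\arcsin e^{-(y+n\pi)/\mathsf a}$. Then $dx_n/dy=-\tan x_n/\mathsf a$, and
\[
Pf(y)=\frac1{\mathsf a}\sum_{n\ge0}\tan x_n\,\big[f(x_n)+f(\pi-x_n)\big].
\]
Let $\mathcal C_\theta$ be the set of positive $C^1$ probability densities on $(0,\pi)$ with $|f'(x)|\le\theta f(x)/x$. For $f\in\mathcal C_\theta$, each term of the sum has logarithmic derivative
\[
-\frac{\tan x}{\mathsf a}\Big(\frac1{\sin x\cos x}+\zeta\Big),\qquad|\zeta|\le\frac\theta x,\quad x=x_n.
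\]
If $\theta\le1$, this is nonpositive, so $Pf$ is nonincreasing. The inequality $(1-e^{-u})^{-1}\le1+1/u$ gives
\[
\frac1{\mathsf a\cos^2x}\le\frac1{\mathsf a}+\frac1{2y}\le\frac{0.52}y,\qquad
\frac{\tan x}{\mathsf ax}\le\frac1{\mathsf a\cos x}\le\sqrt{\frac{0.52}{\mathsf ay}}\le\frac{0.1}y.
\]
Therefore $P\mathcal C_\theta\subset\mathcal C_{0.52+\theta/10}$.

Let $f\in\mathcal C_{3/4}$. Then $g=Pf$ is nonincreasing and belongs to $\mathcal C_{3/5}$, so
\[
g(\pi^-)\le g(y)\le g(\pi^-)(\pi/y)^{3/5}.
\]
Integration gives $\frac2{5\pi}\le g(\pi^-)\le\frac1\pi$. Subtracting the constant $\frac2{25\pi}\le g/5$, we find
\[
Pf=\tfrac2{25\pi}+\tfrac{23}{25}f_1,\qquad f_1\in\mathcal C_{3/4}.
\]
Hence $\|P^nf-P^n\tilde f\|_1\le2(23/25)^n$ for all $f,\tilde f\in\mathcal C_{3/4}$. It follows that $P^nf$ converges to an invariant density $f_*$, which is independent of $f$ and has the stated bounds.

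A smooth positive density on $[0,\pi]$ lies in some $\mathcal C_\theta$, and so enters $\mathcal C_{3/4}$ after finitely many steps. Such densities are dense among all probability densities, and $P$ does not increase the $L^1$ norm. This proves the convergence for every density, uniformly on compact sets. \qed

\subsection{Proof of Proposition~\ref{p:free}}
By \eqref{free}, $p\dot{\bar p}=-iw$ and $q\dot{\bar q}=-3iw$. Taking real and imaginary parts gives
\begin{equation}\label{red1}
\dot\Lambda=0,\qquad\dot r=2h\sin\chi,\qquad r\dot\vartheta=1+h\cos\chi.
\end{equation}
Taking the modulus and the logarithmic derivative of the identity $q^2/p^2=w/(w-1)$ gives
\begin{equation}\label{red2}
|w|=h(3+\Lambda/r),\qquad\dot h=0,\qquad\dot\chi=2h|w|\Lambda/r^2.
\end{equation}
For $h=h_*$, the equation $|w|=3h$ has the two simple roots $\chi=\pm\chi_*$. These give the two self-similar solutions.

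For $\Lambda=\pm1$, we have $r=h\Lambda/(|w|-3h)$, so $\chi$ solves an autonomous scalar equation. As $t$ runs over $\mathbb R$, the angle $\chi$ increases from $-\chi_*$ to $\chi_*$ if $\Lambda=1$. It decreases from $-\chi_*$ to $\chi_*-2\pi$ if $\Lambda=-1$. At both ends $r\to\infty$, and $\chi$ is within $O(1/r)$ of its limit. By \eqref{red1},
\[
r=b|t|+O(\log|t|),\qquad\dot\vartheta=k/|t|+O(t^{-2}\log|t|).
\]
Since $\chi$ and $h$ determine $q/p$ up to sign, this gives \eqref{scat} after a rotation and, if needed, an exchange. The last assertion follows from the invariance of \eqref{free} under rotations, time shifts and the scaling $Y\mapsto cY(t/c^2)$. \qed

\subsection{Proofs of Lemma~\ref{l:apriori} and Proposition~\ref{p:ref}}

\begin{proof}[Proof of Lemma~\ref{l:apriori}]
We argue by continuity, assuming the first bound in (a), $|h_j-h_*|\le1/10$ and $r_j\le C_0$. Then $\Re(X_j-X_l)\ge0.4\cdot2^{-j}$ for $j<l$, and both triples are much smaller than this distance.

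The complex conjugate of the velocity induced by level $l$ is holomorphic away from that level, and equals
\[
V_l(z)=-\frac{3i\gamma_l}{z-X_l}+\frac{4i\gamma_l^2M(Y_l)}{3(z-X_l)^3}+O\Big(\frac{\gamma_l^{5/2}|Y_l|^3}{|z-X_l|^4}\Big).
\]
This expansion can be differentiated in $z$. The quantity $\overline{U_{jl}}$ is the average of $V_l$ over level $j$ with weights $(2,2,-1)/3$; its term linear in $Y_j$ vanishes. The quantity $\overline{E_{jl}}$ consists of difference quotients of $V_l$, with leading term $V_l'(X_j)Y_j$. Taylor's formula now gives (b) and (c).

In particular, $|\sum_lE_{jl}|\le C\delta|Y_j|$. Together with \eqref{red1} and \eqref{red2}, this gives $|\dot h_j|\le C\delta$ and $|\dot r_j|\le2+C\delta r_j$.

Finally, consider $\dot X_j-\dot X_{j+1}$. A level $l<j$ contributes at most $C\gamma_l^{1/2}2^{-j}$, because $V_l$ has Lipschitz constant at most $\gamma_l^{1/2}$ on the convex hull of levels $j$ and $j+1$. The levels $l\ge j$ contribute at most $C\gamma_j^{1/2}$ in total. Hence $|\dot X_j-\dot X_{j+1}|\le C\delta2^{-j}$. For small $\delta$, these estimates improve all the assumed bounds.
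\end{proof}

We next pass to self-similar variables. Under either of the substitutions
\begin{equation}\label{ss}
Y(t_j+s)=s^{1/2+ik}e^{i\theta}y(s),\qquad Y(t_j-s)=s^{1/2-ik}e^{i\theta}\,\overline{y(s)},
\end{equation}
the equation $\dot Y=F(Y)+E$ becomes
\begin{equation}\label{G}
s\,y'=G(y)+s\,\cE,\qquad G(y)=F(y)-(\tfrac12+ik)y,\qquad G(Y_+)=0.
\end{equation}
Here $\cE$ is $s^{-1/2}E$ or $s^{-1/2}\bar E$, multiplied by a number of modulus one that depends only on $s$ and $\theta$. For system \eqref{sys}, we have $|\cE|\le C\delta$ when $y$ is near $Y_+$.

\begin{lemma}\label{l:norm}
The eigenvalues of $L=DG(Y_+)$ are $0,0,-1,-1$. There are a Euclidean norm $\|\cdot\|$ and a ball $\mathcal U$ centered at $Y_+$, both depending on $\eta$, such that the following holds. For any two solutions of \eqref{G} in $\mathcal U$, with perturbations $\cE$ and $\tilde\cE$, the distance $d=\|y-\tilde y\|$ satisfies
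\begin{equation}\label{two}
-\frac{1+\eta}s\,d-\|\cE-\tilde\cE\|\le d'\le\frac\eta s\,d+\|\cE-\tilde\cE\|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{red2}, the variables $(h,\Lambda,r,\vartheta)$ are coordinates near $Y_+$, and $\chi$ is a smooth function of $(h,\Lambda/r)$. In these coordinates,
\[
G=\Big(0,\ -\Lambda,\ 2h\sin\chi-r,\ \frac{1+h\cos\chi}r-k\Big).
\]
At $\Lambda=0$ the Jacobian matrix is triangular, with diagonal $(0,-1,-1,0)$. Rescaling the coordinates makes its off-diagonal entries as small as we wish. We obtain an inner product for which
\[
-(1+\eta)\|v\|^2\le\langle DG(y)v,v\rangle\le\eta\|v\|^2
\]
for all $y$ in a small ball. This implies \eqref{two}.
\end{proof}

We take $\mathcal U$ so small that $r\ge b/2$ on it.

\begin{proof}[Proof of Proposition~\ref{p:ref}]
Use the second substitution in \eqref{ss} with $\theta=\alpha_j$, and write $y=Y_++v$. Let $v$ be continuous on $(0,t_j]$ with $|v(s)|\le s$. Given the corresponding path $Y_j$, solve \eqref{sys} for all the other variables, starting from their prescribed values at $t=0$.

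On $[0,t_j]$ we have $r_l\ge ct_l$ for $l<j$. These equations therefore have Lipschitz constant $C/t_{j-1}$, and their solution depends on $v$ with a bounded Lipschitz constant in the supremum norm. The resulting perturbation $\cE[v]$ satisfies
\[
|\cE[v]|\le C\delta,\qquad|\cE[v]-\cE[v_1]|\le C\delta\sup|v-v_1|.
\]
Consider the map that sends $v$ to
\[
s\mapsto\int_0^s(s/\tau)^L\Big(\frac{G(Y_++v)-Lv}\tau+\cE[v]\Big)(\tau)\,d\tau.
\]
We have $|(s/\tau)^L|\le C(s/\tau)^{1/2}$, and the numerator is quadratically small in $v$. In the norm $\sup|v(s)|/s$, the map thus sends the unit ball into the ball of radius $C(t_j+\delta)$, with Lipschitz constant $C(t_j+\delta)$. Its fixed point is the required solution.
\end{proof}

\subsection{Proof of Proposition~\ref{p:step}}
We use downward induction on $j$. The levels beyond $j$ do not collapse, by the induction hypothesis. The levels $l<j$ satisfy $r_l\ge ct_l$ for $t\le3t_j$, by Lemma~\ref{l:apriori}. Up to that time, the solution can therefore be continued as long as $r_j>0$. Write
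\[
\beta=\beta_j,\qquad\kappa=\kappa_j,\qquad s_1=t_j\beta^{1-\sigma},\qquad t_\pm=t_j\pm s_1.
\]

\smallskip\noindent\emph{Step 1: the approach.}
We compare the truncated solution with the reference collapse of Proposition~\ref{p:ref}, marked by tildes. Put $s=t_j-t$, define $y$ and $\tilde y$ by the second substitution in \eqref{ss} with $\theta=\alpha_j$, and let
\[
d=\|y-\tilde y\|,\qquad
D=\max_{l\le j}|X_l-\tilde X_l|+\max_{l<j}|Y_l-\tilde Y_l|+2^{4j}\gamma_{j+1}|X_{j+1}-\tilde X_{j+1}|.
\]
The last term is omitted for $j=m$. At $t=0$ we have $d+D\le C\beta$.

The two systems differ in two ways. First, for $j<m$, level $j+1$ is merged in the reference. In the truncated solution $|Y_{j+1}|^2\le Ct_j$. By Lemma~\ref{l:apriori}(b,c), the resulting source terms in $\dot D$ and in $\cE$ are at most
\[
C2^{4j}\gamma_{j+1}^2t_j\le C\beta/t_j.
\]
Second, some levels are present in only one system: those beyond $j+1$, or the merged level $m+1$ when $j=m$. They contribute $O(\beta)$, by \eqref{ineq} and the choice of $m$. Consequently, as long as $y\in\mathcal U$ and $D\le\min(t_{j-1},\beta/t_j)$,
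\[
\dot D\le C\big(D/t_{j-1}+\sqrt s\,d+\beta/t_j\big),\qquad\|\cE-\tilde\cE\|\le C(d+\beta/t_j).
\]
Apply the left inequality in \eqref{two} and Gr\"onwall's lemma to $s^{1+\eta}d$, and insert the result into the inequality for $D$. We obtain
\begin{equation}\label{approach}
d\le C\beta(t_j/s)^{1+\eta},\qquad D\le C\beta.
\end{equation}
For $s\ge s_1$ this gives $d\le C\beta^{\sigma-\eta}$, which improves the assumed bounds. Thus \eqref{approach} holds on $[0,t_-]$.

At $s=t_j\beta^{1/3}$, we have $|y-Y_+|\le C\beta^{1/3}$. Since $|\dot h_j|\le C\delta$, we conclude that
\begin{equation}\label{entry}
|y-Y_+|\le\beta^{\sigma/2},\qquad|h_j-h_*|\le C\beta^{1/3}\qquad\text{at }t=t_-.
\end{equation}

\smallskip\noindent\emph{Step 2: the value of $\Lambda$.}
Write $\Lambda=\Lambda(Y_j)$ and $\tilde\Lambda=\Lambda(\tilde Y_j)$. The displacement changes $Y=Y_j^\ini$ by
\[
\eps\big(\partial\xi(2^{-j})\,Y+\bar\partial\xi(2^{-j})\,\bar Y\big)+O(\eps t_j).
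\]
To first order, the term with $\partial\xi$ only multiplies $\Lambda(Y)=O(t_j^2)$ by a factor. The term with $\bar\partial\xi$ adds $2\eps\Re(\bar\partial\xi(2^{-j})\,\overline{M(Y)})$. By \eqref{Yin} and Definition~\ref{d:datum},
\begin{equation}\label{L0}
\Lambda(0)-\tilde\Lambda(0)=\eps t_jZ_j+A_j\big(\tfrac12+t_j^{1/4}\big)+O\big(\eps t_j(\eps+\sqrt{t_j})\big).
\end{equation}
For $j=m$, the term containing $A_m\le\eps^2t_m$ is part of the error.

Since $F$ conserves $\Lambda$, only the terms $E_{jl}$ contribute to the derivative of $\Lambda-\tilde\Lambda$. Apart from $E_{j,j+1}-E^0_{j,j+1}$, their contribution is $O(s(d+D+\beta))$. By \eqref{approach}, its integral is $O(\beta t_j^2)$.

For $j<m$, formula \eqref{quad} shows that the remaining term contributes
\[
2\Re\frac{-4i\gamma_{j+1}^2M(Y_{j+1})M(Y_j)}{(X_j-X_{j+1})^4}+O\big(2^j\sqrt{t_j}\,A_j/t_j\big).
\]
On $[0,t_-]$, we have
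\begin{align*}
X_j-X_{j+1}&=2^{-j-1}\big(1+O(2^jt_j)\big),\\
M(Y_j)&=s^{1-2ik}e^{2i\alpha_j}\overline{M_+}+O\big(s(d+s)\big),\\
M(Y_{j+1})&=t^{1+2ik}e^{2i\theta_{j+1}}M_++O(t_j^2).
\end{align*}
For $t\ge2t_{j+1}$, the last line follows from \eqref{burst} at level $j+1$, because $\kappa_{j+1}\le t_j$. For smaller $t$, both $M(Y_{j+1})$ and the leading term are $O(t_{j+1})$.

The time integral of the leading product is the Beta integral $I_*t_j^3$; the omitted interval $[t_-,t_j]$ has relative weight $O(\beta)$. By \eqref{Aalpha}, the total contribution is
\[
\tfrac12A_j\sin(2\theta_{j+1}+2\alpha_j)+O\big(A_j(2^j\sqrt{t_j}+\beta)\big).
\]
Now $\frac12+\frac12\sin(2\theta_{j+1}+2\alpha_j)=\sin^2\phi_{j+1}$, and $\tilde\Lambda(t_-)=O(s_1^2)$. Adding \eqref{L0}, we obtain for all $j\le m$
\begin{equation}\label{Lam}
|\Lambda(t_-)-\lambda_j|\le C\beta t_j\big(2^j\sqrt{t_j}+\beta\big)\le\kappa^{1/3}\beta t_j.
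\end{equation}
Put $\Lambda_-=\Lambda(t_-)$. Since the level is regular and $B\sigma$ is large,
\begin{equation}\label{Lam2}
\Lambda_-/\lambda_j=1+O(\kappa^{1/12}),\qquad c\beta^{-\sigma}\le s_1/|\Lambda_-|\le\beta^{-2\sigma}.
\end{equation}

\smallskip\noindent\emph{Step 3: the near collapse.}
Let $\hat Y$ be the solution of \eqref{free} which, at time $t_-$, has $h=h_*$, has the same $(\Lambda,r,\vartheta)$ as $Y_j$, and is close to $Y_j$. By \eqref{entry},
\[
|Y_j-\hat Y|\le C\beta^{1/3}\sqrt{s_1}\qquad\text{at }t=t_-.
\]
Write $\hat Y$ in the form given by Proposition~\ref{p:free}. Comparing \eqref{entry} with the first line of \eqref{scat} gives
\[
t'=t_j+O(s_1\beta^{\sigma/2}),\qquad\alpha'+k\log|\Lambda_-|=\alpha_j+O(\beta^{\sigma/2}).
\]
Along $\hat Y$, the variable $r$ is comparable to $|\Lambda_-|+|t-t'|$, and $|DF|\le C_0/r$ nearby. The perturbation in \eqref{sys} is $O(\sqrt{s_1})$. Gr\"onwall's lemma on $[t_-,t_+]$ and \eqref{Lam2} give
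\[
\frac{|Y_j-\hat Y|}{|\hat Y|}\le C(\beta^{1/3}+s_1)\Big(\frac{s_1}{|\Lambda_-|}\Big)^{C_0}\le C\beta^{1/3-2C_0\sigma}\le\beta^{1/4}.
\]
The last inequality fixes the choice of $\sigma$. By the second line of \eqref{scat},
\[
Y_j(t_+)\simeq s_1^{1/2+ik}\big(e^{i\theta_j}Y_++O(\beta^{\sigma/2})\big),\qquad
\theta_j:=\alpha_j+c_{\sgn\Lambda_-}-2k\log|\Lambda_-|.
\]
Whether an exchange is needed here depends only on $\sgn\Lambda_-$. Formula \eqref{theta} follows from \eqref{Lam2}.

\smallskip\noindent\emph{Step 4: the expansion.}
Use the first substitution in \eqref{ss} with $\theta=\theta_j$, and compare $y$ with the constant solution $Y_+$. The right inequality in \eqref{two} gives
\[
|y(s)-Y_+|\le Cs_1^{-\eta}\beta^{\sigma/2}+C\delta s\le\kappa+C\delta s,\qquad s_1\le s\le1-t_j.
\]
Here we used $s_1\ge\beta^{B^2+1}$, the value of $\eta$, and $\beta^{\sigma/4}\le\kappa$. For small $\delta$, the solution therefore stays in $\mathcal U$, and \eqref{burst} holds.

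Finally, $r_j\ge\frac b2|t-t_j|$ outside $[t_-,t_+]$. Inside this interval, $r_j\ge(|\Lambda_-|+|t-t'|)/C_0$, with $|\Lambda_-|\ge\beta^{1+\sigma}t_j$. These bounds give \eqref{rbound}. \qed

\subsection{Proof of Proposition~\ref{p:cont}}
By \eqref{map}, the two values of $\theta_J$ differ by $O(t_J^{1/12})$ modulo $2\pi$. Both solutions have $\lambda_J>0$, so the same exchange applies to both in \eqref{burst}.

Use the first substitution in \eqref{ss} for level $J$, with one common angle for the two solutions, and let $d$ be the distance between the two functions $y$. Let $D$ be the largest difference between the variables $X_l$, $l\le J$, and $Y_l$, $l<J$. On $[0,2t_J]$, these variables stay within $Ct_J/\sqrt{t_{J-1}}$ of their unperturbed initial values. Hence $D\le t_J^{1/2}$ there, and $d\le Ct_J^{1/12}$ at $t=2t_J$.

For $t\ge2t_J$, the levels beyond $J$ contribute at most $C\gamma_{J+1}^{1/2}\le t_J$ to the equations. We have $|Y_l|\ge\gamma_J^3$ for $l<J$. As long as $D\le\gamma_J^4$, Lemmas~\ref{l:apriori} and~\ref{l:norm} therefore give
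\[
\dot d\le\frac{\eta\,d}{t-t_J}+C(d+D+t_J),\qquad
\dot D\le C_0\Big(\sum_{l<J}\frac1{r_l}\Big)D+C(d+D+t_J).
\]
By \eqref{sum},
\[
d+D\le Ct_J^{1/12-\eta}\gamma_J^{-C_0}\le\gamma_J^5,
\]
provided $B$ is large. This closes the continuity argument and proves the claim. \qed

\subsection{Proof of Proposition~\ref{p:ws}}
All constants in this proof are absolute. Choose a smooth nonincreasing function $\psi$ with $\psi(s)=1-s^2$ for $s\le1/2$ and $\psi(s)=0$ for $s\ge1$. Define
\[
\Phi_t(x)=\rho^2\sum_n\sgn(g_n)\,\psi\Big(\frac{|x-z_n(t)|}\rho\Big),\qquad
Q(t)=\rho^2\Big(\sum_n|g_n|+\nu\Big)-\int\Phi_t\,d\omega_t.
\]
Then $\|\Phi_t\|_{C^2}\le C$, and $|\nabla\Phi_t(x)|\le C|x-z_n|$ on the disc $B(z_n,\rho)$. Definition~\ref{d:reg}(a) gives $Q(0)\le C\nu$ and
\[
Q\ge\int(\rho^2-|\Phi|)\,d|\omega|\ge\frac I4,\qquad
I:=\int\min\big(\rho^2,\min_n|x-z_n|^2\big)\,d|\omega|.
\]
Put $\bar Q(t)=\nu+\sup_{[0,t]}Q$. We work on the maximal interval on which $\bar Q\le\rho^{20}$. Let $B_n=B(z_n,\rho/4)$, let $\Omega$ be the complement of these discs, and let $\Gamma_n=\omega(B_n)$. Then $|\omega|(\Omega)\le16I/\rho^2$.

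\smallskip\noindent\emph{The circulations.}
Take a cutoff $\varphi$ that moves with $z_n$, equals one on $B(z_n,\rho/2)$ and is supported in $B(z_n,\rho)$. Both $\partial_t\varphi$ and $H^\nu_\varphi$ are $O(\rho^{-2})$. The first is supported in $\Omega$, and the second vanishes unless one of its arguments lies in $\Omega$. Definition~\ref{d:reg} gives $|\Gamma_n-g_n|\le C\rho^{-4}\bar Q$. There are at most $1/\rho$ vortices, so
\begin{equation}\label{mass}
\sum_n|\Gamma_n-g_n|\le C\rho^{-5}\bar Q,\qquad
|\omega|(B_n)\le\sum_l|g_l|+\nu-\sum_{l\ne n}|\Gamma_l|\le2|g_n|.
\end{equation}

\smallskip\noindent\emph{The quadratic term.}
We split $\iint H^\nu_\Phi\,d\omega\,d\omega$ according to the positions of the two points.

The set $\Omega\times\Omega$ contributes $O(\rho^{-4}I^2)$. If both points lie in $B(z_n,\rho/2)$, then $H^\nu_\Phi=0$, because $\nabla\Phi(x)-\nabla\Phi(y)$ is parallel to $x-y$. In particular, $B_n\times B_n$ contributes nothing.

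For $x\in\Omega$ and $y\in B_l$, we have
\[
2H^\nu_\Phi(x,y)=K(x-z_l)\cdot\nabla\Phi(x)+O\big(|y-z_l|/\rho+\nu/\rho^2\big).
\]
Indeed, the left side and the leading term both vanish if $x\in B(z_l,\rho/2)$, and otherwise $|x-y|\ge\rho/4$. Integrate this formula, and replace $\Gamma_l$ by $g_l$ using \eqref{mass}. The pairs with exactly one point in $\Omega$ then contribute
\[
\int_\Omega\nabla\Phi(x)\cdot\sum_lg_lK(x-z_l)\,d\omega(x)+O\big(\rho^{-7}\bar Q^{3/2}+\nu\rho^{-2}\big).
\]

The remaining pairs contribute
\[
\sum_{n\ne l}\int_{B_n}\int_{B_l}K_\nu(x-y)\cdot\nabla\Phi(x)\,d\omega(y)\,d\omega(x).
\]
Let $I_n=\int_{B_n}|x-z_n|^2\,d|\omega|$. By the Cauchy--Schwarz inequality and \eqref{mass}, replacing $K_\nu(x-y)$ by $K(x-z_l)$ produces an error of at most
\[
C\nu\rho^{-2}+C\sum_{n\ne l}\frac{\sqrt{|g_n|I_n\,|g_l|I_l}}{|z_n-z_l|^2}
\le C\nu\rho^{-2}+C\sum_{n\ne l}\frac{|g_l|I_n}{|z_n-z_l|^2}
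\le C\nu\rho^{-2}+CSI.
\]
Replacing $\Gamma_l$ by $g_l$ produces a further error $O(\rho^{-6}\bar Q^{3/2})$.

\smallskip\noindent\emph{Conclusion.}
On $B(z_n,\rho)$, the vectors $K(x-z_n)$ and $\nabla\Phi(x)$ are orthogonal. The leading terms above, together with $\int\partial_t\Phi\,d\omega$, thus add up to
\[
\sum_n\int_{B(z_n,\rho)}\nabla\Phi(x)\cdot\Big(\sum_{l\ne n}g_lK(x-z_l)-\dot z_n\Big)\,d\omega(x).
\]
By \eqref{PV}, the bracket is $O(S|x-z_n|)$, so this sum is $O(SI)$. Since $\rho^{-7}\bar Q^{3/2}\le\bar Q$, Definition~\ref{d:reg}(b) yields
\[
\bar Q(t)\le C\nu\rho^{-2}+C\int_0^t(1+S)\bar Q\,ds.
\]
Gr\"onwall's lemma and \eqref{small} give $\bar Q\le C\rho^{21}<\rho^{20}$, so the estimate holds on all of $[0,1]$. The distance to be estimated is at most
\[
C\sqrt I+|\omega|(\Omega)+\sum_n|\Gamma_n-g_n|\le\rho.\qquad\qed
\]

\subsection{Proof of Theorem~\ref{main}}
We first simplify the error. By conditioning and dominated convergence, we may take $\xi_0$ deterministic, as long as the limit we find does not depend on $\xi_0$ or on the density of $a$. By approximation in total variation, we may assume that this density has compact support. Then $\|\xi\|_{C^2}\le R$ for some $R\ge1$. Replacing $(\eps,\xi)$ by $(R\eps,\xi/R)$ preserves the condition $\nu\le\eps^N$, so we may assume that $\|\xi\|_{C^2}\le1$.

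\smallskip\noindent\emph{Step 1: the first random phase.}
Drop the small terms in \eqref{lambda} and \eqref{theta} at levels $m$ and $m-1$. That is, put $u=\eps/\beta_{m-1}\in[0,1]$ and define
\begin{align*}
\hat\phi&=\alpha_m+\alpha_{m-1}+\tfrac\pi4+c_{\sgn Z_m}-2k\log|\eps t_mZ_m|,\\
\hat\lambda&=uZ_{m-1}+(1-u)\sin^2\hat\phi,\\
x^\eps_{m-1}&=\alpha_{m-1}+\alpha_{m-2}+\tfrac\pi4+c_{\sgn\hat\lambda}-2k\log|\beta_{m-1}t_{m-1}\hat\lambda|\in\T.
\end{align*}
These are functions of $a\in\mathbb R^2$.

\begin{lemma}\label{l:compact}
Every sequence $\eps\to0$ has a subsequence along which the density $f^\eps$ of $x^\eps_{m-1}$ converges in $L^1$. Moreover, the probability that $\min(|Z_m|,|\hat\lambda|)<t_{m-1}^{1/200}$ tends to zero.
\end{lemma}

\begin{proof}
Both $Z_m$ and $Z_{m-1}$ are affine functions of $a$ with bounded coefficients. By Definition~\ref{d:err}, their gradients are bounded away from zero for small $\eps$. Pass to a subsequence along which these coefficients converge, as do $u$ and the additive constants modulo $\pi$. Then $Z_m\to Z$ and $Z_{m-1}\to Z'$, where $Z$ and $Z'$ are nonconstant affine functions.

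On each of the half-planes $\pm Z>0$, the function $\hat\lambda$ converges in $C^1_{\rm loc}$ to a function of the form
\[
uZ'+(1-u)\sin^2(\mathrm{const}-2k\log|Z|).
\]
This function is real analytic. It is nonconstant, because the squared sine is not affine and $Z'$ is not constant. Hence both the function and its gradient are nonzero almost everywhere. Since $a$ has a density, the second assertion follows.

We also see that $x^\eps_{m-1}$ converges in $C^1_{\rm loc}$, on an open set of full measure, to a function $x^0$ with nonzero gradient. This implies convergence of the densities in $L^1$. Indeed, by approximation and a partition of unity, we may assume that $a$ has a continuous density supported in a small disc on which $(x^0,a_1)$ or $(x^0,a_2)$ is a coordinate system. The change of variables formula then gives uniform convergence.
\end{proof}

\smallskip\noindent\emph{Step 2: iteration of the map.}
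Set $x_j^\eps=T^{m-1-j}(x^\eps_{m-1})$ for $j<m$, and $x_j^\eps=0$ for $j\ge m$. By Lemma~\ref{l:compact} and Proposition~\ref{p:T}, the density of $x^\eps_j$ tends to $f_*$ in $L^1$ for each fixed $j$. Consequently,
\begin{equation}\label{xconv}
\operatorname{Law}\big((x_j^\eps)_{j\ge1}\big)\to\hat\mu_\phys.
\end{equation}
Let $\mathcal G_J^\eps$ be the event that
\[
\min(|Z_m|,|\hat\lambda|)\ge t_{m-1}^{1/200}\qquad\text{and}\qquad|\sin x^\eps_{j+1}|\ge t_j^{1/100}\quad\text{for }J\le j\le m-2.
\]
We claim that
\begin{equation}\label{prob}
\liminf_{\eps\to0}\mathbb P(\mathcal G_J^\eps)\ge1-Ct_J^{1/250}.
\end{equation}
By Proposition~\ref{p:T}, the set $\{|\sin x|<t_j^{1/100}\}$ has $\mu_\phys$-measure at most $Ct_j^{1/250}$. Fix $\tau>0$. By Lemma~\ref{l:compact} and the lower bound on $f_*$, there is a constant $W$ such that $\|(f^\eps-Wf_*)_+\|_1\le\tau$ for all small $\eps$. By invariance of $f_*$, the probability that the second condition fails for some $j\ge J'$ is at most $\tau+CWt_{J'}^{1/250}$. For the finitely many indices $J\le j<J'$, we use convergence of the densities. Letting $J'\to\infty$ and then $\tau\to0$ proves \eqref{prob}.

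On $\mathcal G_J^\eps$, level $m$ is regular, and \eqref{theta} gives $\phi_m=\hat\phi+O(t_{m-1}^{1/12})$. Hence
\[
\frac{\lambda_{m-1}}{\beta_{m-1}t_{m-1}}=\hat\lambda+O(t_{m-1}^{1/12}),
\]
and level $m-1$ is regular too. The truncated solution is therefore regular. Moreover, with distances measured in $\T$,
\begin{equation}\label{shadow}
|\phi_j-x_j^\eps|\le t_j^{1/13}\qquad\text{for }J\le j\le m-1.
\end{equation}
For $j=m-1$, this follows from \eqref{theta} and $\frac1{12}-\frac1{200}>\frac1{13}$. If it holds for $j+1$, then $|\phi_{j+1}-x_{j+1}^\eps|\le t_j$, and so
\[
\sin^2\phi_{j+1}+t_j^{1/4}=\sin^2x^\eps_{j+1}\,\big(1+O(t_j^{1/4-1/50})\big).
\]
Formula \eqref{map} then gives \eqref{shadow} for $j$.

\smallskip\noindent\emph{Step 3: identification of the limit.}
Associate with a regular solution the point $z\in\prod_nC([0,1];\C)$ formed by the trajectories of its levels $j\le m-2$, with all the other components set to zero. By Corollary~\ref{c:map}, the speeds in each level are bounded independently of $\eps$ and $\xi$. All these points, and the point $0$, thus lie in one compact set $\mathcal Z$ for the product topology. Since $\sum|g_n|<\infty$, the map $z\mapsto\sum_ng_n\delta_{z_n}$ is continuous from $\mathcal Z$ to $\mathcal X$.

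Let $\mathcal S_J\subset\mathcal Z\times\T^{\mathbb N}$ consist of the pairs $(z,x)$ with the following property: there is a sequence of regular solutions with $\eps\to0$, and with arbitrary fields $\|\xi\|_{C^2}\le1$, that converges to $z$ and satisfies
\[
\limsup|\phi_j-x_j|\le t_j^{1/13}\qquad\text{for every }j\ge J.
\]
A diagonal argument shows that $\mathcal S_J$ is closed, hence compact. These sets increase with $J$. Their definition involves neither the law of the error nor the regularization.

The union $\mathcal S=\bigcup_J\mathcal S_J$ is a graph over $x$. To see this, let $(z,x)$ and $(z',x)$ belong to $\mathcal S$. For every large $J$, the phases $\phi_{J+1}$ of the two approximating sequences eventually differ by at most $3t_{J+1}^{1/13}\le t_J$. By Proposition~\ref{p:cont}, the trajectories $z$ and $z'$ differ by at most $\gamma_J$ in all levels $l<J$. Letting $J\to\infty$ gives $z=z'$.

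We write this graph as $z=z(x)$. The function $z(x)$ is continuous on the projection of each compact set $\mathcal S_J$, and is therefore Borel. Define
\[
\mathcal R(x)=\sum_ng_n\delta_{z_n(x)}.
\]

Let $z^\eps\in\mathcal Z$ be the point associated with the random truncated solution if that solution is regular, and let $z^\eps=0$ otherwise. Consider any weak limit point of the laws of $(z^\eps,x^\eps)$. By compactness and \eqref{shadow}, any given neighborhood of $\mathcal S_J$ contains $(z^\eps,x^\eps)$ on the event $\mathcal G_J^\eps$, once $\eps$ is small. By \eqref{prob}, the limit point gives $\mathcal S_J$ mass at least $1-Ct_J^{1/250}$. It is therefore concentrated on the graph $\mathcal S$. By \eqref{xconv}, its second marginal is $\hat\mu_\phys$.

These two facts determine the limit point uniquely. Hence $\sum_ng_n\delta_{z_n^\eps}$ converges in law to the measure $\bP$ defined by \eqref{formula}.

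\smallskip\noindent\emph{Step 4: return to the fluid equation.}
The truncated solution is regular with probability tending to one. On this event, put $\ell=\min(\eps,t_m)$. By \eqref{ineq} and the choices of $m$ and $N$, we have $\nu\le\ell^B$ and $\gamma_{m+1}\le\ell^B$. The discarded levels have total variation at most $6\gamma_{m+1}$. Thus $\omega^\eps$ is a $7\ell^B$-regularized solution with the truncated datum.

We apply Proposition~\ref{p:ws} with $\rho=\ell^3$. All circulations in the truncated system have modulus at least $\gamma_m\ge\ell$. By \eqref{rbound}, we have $r_j\ge\ell^3$, so all mutual distances are at least $c\ell^2\ge4\rho$. Moreover, $S\le1+C_0\sum_j1/r_j$. By \eqref{rbound} and \eqref{sum},
\[
\int_0^1(1+S)\,dt\le C_0\log(1/\ell).
\]
Condition \eqref{small} follows from $7\ell^{B-C_1C_0}\le\ell^{69}$, which holds when $B$ is large. We conclude that
\[
\sup_t\Big\|\omega^\eps_t-\sum_ng_n\delta_{z^\eps_n(t)}\Big\|_*\le\ell^3+C\gamma_{m-1}\to0.
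\]
Together with Step 3, this proves (i) and \eqref{formula}.

\smallskip\noindent\emph{Step 5: properties of the limit.}
Let $(z,x)\in\mathcal S$. Along the approximating sequence, the distance between any two given vortices is bounded below, by Lemma~\ref{l:apriori} and Corollary~\ref{c:map}. The velocity that level $l$ induces at any other level is at most $\gamma_l^{1/2}$. We may therefore pass to the limit in the integral form of \eqref{PV}. The trajectories $z_n$ are $C^1$ solutions that start at $z_n^\ini$ and never meet. The function $H_\varphi$ is bounded and is continuous off the diagonal, so dominated convergence gives \eqref{weak}. This proves (ii).

Fix $t>0$. The measure $\mathcal R(x)_t$ determines $M(Y_j(t))$ for every $j$, since each level is identified by its circulations. Passing to the limit in \eqref{burst} gives, for all large $j$,
\[
M(Y_j(t))=(t-t_j)^{1+2ik}\,e^{2i(x_j-\alpha_{j-1}-\pi/4)}\,M_+\big(1+O(\delta)\big).
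\]
Thus $\mathcal R(x)_t=\mathcal R(x')_t$ implies that $|x_j-x_j'|\le C\delta$ for all large $j$.

Since $T$ is mixing, $T\times T$ is ergodic. For small $\delta$, the set $\{|x-x'|\le C\delta\}\subset\T^2$ has $\mu_\phys\otimes\mu_\phys$-measure less than one. The probability that an orbit stays in this set for $n$ consecutive steps therefore tends to zero as $n\to\infty$. It follows that $\mathcal R(x)_t\ne\mathcal R(x')_t$ for $\hat\mu_\phys\otimes\hat\mu_\phys$-almost every pair $(x,x')$. This proves (iii). \qed

\subsection{Proof of Corollary~\ref{cor}}
An admissible error remains admissible after conditioning on any event of positive probability. Theorem~\ref{main}(i) therefore holds conditionally on every such event determined by $\xi$, which gives the first assertion. The second follows from independence and part (iii).

For the last assertion, apply part (i) to the smooth Navier--Stokes solutions with viscosity $\eps^N$ and data mollified at scale $\eps^N$. Any neighborhood of a path in the support of $\bP$ has positive probability for all small $\eps$, and so contains one of these solutions. \qed

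\end{document}
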